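# Microscopic derivation of the domain wall profiles of the gapless XXZ chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two oppositely magnetised half chains, joined and evolved with the spin-1/2 XXZ Hamiltonian, sustain a ballistic spin current. Collura, De Luca and Viti found its profile in closed form under the hypotheses of generalized hydrodynamics. We prove their formulae from the unitary dynamics, for every polarisation and every root of unity $\Delta=\cos(\pi Q/P)$, and show that the transferred spin is self-averaging. This follows from a more general theorem: any finite arrangement of ergodic domains has a deterministic Euler limit, given by the unique solution of an explicit fixed-point problem. Thermal domains with unequal temperatures and fields are included. Neither local equilibration nor the string hypothesis is assumed.

***Introduction.—*** Cold atoms make it possible to follow transport in an isolated quantum system [1]. The basic protocol joins two differently prepared halves and lets them evolve. For integrable chains the accepted description is generalized hydrodynamics (GHD) [2,3]. It postulates that each fluid cell relaxes to a generalized Gibbs ensemble, described by Bethe strings.

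Within GHD, Collura, De Luca and Viti [4] solved the junction of two infinite-temperature XXZ domains in opposite fields. Their current depends discontinuously on the anisotropy. Later work added quantum fluctuations around this background [5].

Microscopic results have addressed other questions: mean currents in eigenstates [6], linear-response bounds and exponents [7,8], the return probability of the pure wall [9], and the fastest particles of an expansion into vacuum [10]. Euler limits have been proved for classical systems, including hard rods [11], the box-ball system [12] and, at small density, the Toda lattice [13]. We know of no such proof for the partially polarised wall, where all string species are populated.

In this letter we give one, for all rational $\gamma/\pi$, where $\Delta=\cos\gamma$. We use the transfer-matrix charges of [7,14], the fusion pattern of [15], and the height-function form of GHD [16]. The new step is an operator-norm conservation law that replaces local equilibration. It is inspired by the div-curl lemma [17].

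***The model.—*** On the infinite chain let
$$H=\sum_yH_{y,y+1},\qquad H_{y,y+1}=s^x_ys^x_{y+1}+s^y_ys^y_{y+1}+\cos\gamma\,\big(s^z_ys^z_{y+1}-\tfrac14\big),$$
with $\gamma=\pi Q/P$ and coprime integers $1\le Q<P$. Put
$$\beta=\pi/P,\qquad \kappa=\tfrac12\sin\gamma,\qquad \zeta_0=\sin\gamma/\sin\beta .$$
Let $\mathcal J_y(\tau)$ be the spin current through the bond $(y,y+1)$, integrated up to time $\tau$. We scale $y=\lfloor xT\rfloor$, $\tau=tT$ and let $T\to\infty$. We write $O_T\to o$ for convergence in mean square, $\langle(O_T-o)^\dagger(O_T-o)\rangle\to0$.

**Theorem 1.** *Let $\sigma(x)=\pm1$ have finitely many jumps, and put $\Sigma(x)=\int_0^x\sigma$. Start from the product state $\propto\prod_ye^{2h\sigma(y/T)s^z_y}$, with $m=\tanh h\in[0,1]$. Then*
$$\frac{\mathcal J_{\lfloor xT\rfloor}(tT)}{T}\to\frac m2\Big[\Sigma(x)-\frac1{2\beta}\int_{-\beta}^{\beta}\Sigma(x-\zeta_0t\sin\varphi)\,d\varphi\Big].\tag1$$

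Take $\sigma(x)=-\mathrm{sign}\,x$ and $\zeta=x/t$. Differentiating (1) gives the macroscopic magnetisation and current for $|\zeta|<\sin\gamma$:
$$s^z=-\frac m{2\beta}\arcsin\frac\zeta{\zeta_0},\qquad j=\frac{m\zeta_0}{2\beta}\Big[\sqrt{1-\zeta^2/\zeta_0^2}-\cos\beta\Big].\tag2$$
These are the profiles of [4].

***Charges and hydrodynamic equations.—*** For $|\mathrm{Im}\,p|,|\mathrm{Im}\,q|<\pi/2$ set $c_k^2=\sinh(ik\gamma)\sinh(q-p-ik\gamma)$. Let $n\le P$ be the first $k\ge1$ with $c_k=0$. The auxiliary module $V(p,q)$ has basis $|0\rangle,\dots,|n-1\rangle$. We call $k$ the *level* and $|0\rangle$ the *top* vector. Its Lax operator, a matrix in the spin of one site, is
$$\begin{aligned}\nu L^{\uparrow\uparrow}|k\rangle&=\cosh(u-p-ik\gamma)|k\rangle,&\nu L^{\uparrow\downarrow}|k-1\rangle&=ic_k|k\rangle,\\ \nu L^{\downarrow\downarrow}|k\rangle&=\cosh(u-q+i(k+1)\gamma)|k\rangle,&\nu L^{\downarrow\uparrow}|k\rangle&=ic_k|k-1\rangle,\end{aligned}\tag3$$
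with $\nu=\sqrt{\cosh(u-p)}\sqrt{\cosh(u-q)}$. Write $U_d(z)=V(z-i\beta d/2,\,z+i\beta d/2)$ and $n_d=\dim U_d$.

The relevant *labels* $d$ come from Euclid's algorithm. Start from the initial pair $(Q,Q-P)$. A pair $a>0>b$ creates the label $a+b$, which replaces the member of the same sign. The process stops when $(1,-1)$ creates $0$. A created label $d\neq0$ has parents $e$ and $d-e$, where $e$ has the sign opposite to $d$, and the next label is $d+e$. Put $w_d=\beta|e|/2$ and $w_0=\beta/2$.

For an interval $I$, let $M_I$ be the ordered product of the $L_y(u=0)$, $y\in I$. A *charge* is $-i\,\mathrm{tr}(\partial M_IM_I^{-1})$, where tr is the normalised auxiliary trace. Let $\mathcal X_d(z)$ be the charge of $\partial_zU_d(z)$. Let $\mathcal X^+(z)$ and $\mathcal X^-(z)$ be those of $\partial_zV(z,0)$ and $\partial_zV(0,z)$. For real $\lambda$ and $|\varepsilon|<w_d$ define
$$\mathcal N_d=\mathcal X_d(\lambda+i\varepsilon)+\mathcal X_d(\lambda-i\varepsilon)\quad(d\ne0),\qquad \mathcal N_0=\mathcal X^+(\lambda-i\varepsilon)+\mathcal X^-(\lambda+i\varepsilon).$$
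These are harmonic in $(\lambda,\varepsilon)$. In the all-up state the density of $\mathcal X_d$ is
$$g_d(z)=-\frac{\sin\beta d}{\cosh2z+\cos\beta d}.$$
For the two initial labels $n_d=1$, so $\mathcal X_d=g_d|I|$.

At each $(x,t)$ the unknowns are bounded harmonic functions $N_d(\lambda,\varepsilon)$ on the strips $|\varepsilon|<w_d$, even in $\varepsilon$ for $d\ne0$. For the initial labels they are prescribed:
$$N_d=2\,\mathrm{Re}\,[xg_d+\kappa tg_d'](\lambda+i\varepsilon).\tag4$$
Put $X_d=\frac12N_d(\lambda,0)$ for $d\ne0$, and $X_0=N_0(\lambda,0)$. Each created label $d\neq0$ has one *edge*, $|\varepsilon|=w_d$. The label $0$ has two edges, $\varepsilon=\pm\beta/2$. At each edge we impose, for almost every $\lambda$,
$$N_d=X_B+\Phi(\lambda,X_A-X_B),\tag5$$
where
$$(X_A,X_B)=\begin{cases}\big(X_{d+e}+X_{d-e},\ N_e(\lambda,\beta d/2)\big),&d\ne0,\\ (X_1,\ X_{-1}),&d=0.\end{cases}$$

The functions $\Phi$, one for each edge, encode the initial state. This state is a tensor product of finitely many adjacent domains in $[-KT,KT]$, with all other spins up. Each domain is the restriction of a translation-invariant ergodic state to a macroscopic interval. At $t=0$, let $\partial_xN_d$ be the density of $\mathcal N_d$ in the domain containing $x$, with $N_d$ equal to $x$ times the all-up density for $x<-K$. Then $\Phi$ is defined by requiring (5) at $t=0$ for all $x$. We show in Sec. S3 that $\Phi(\lambda,\cdot)$ is a function on $\mathbb R$ with slopes in $[0,1]$.

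**Theorem 2.** *Equations (4) and (5) have a unique bounded solution. At time $tT$, the operator $T^{-1}\mathcal N_d$ on $(xT,x'T]$ converges in mean square to $N_d(x',t)-N_d(x,t)$. Moreover,*
$$\frac{\mathcal J_{\lfloor xT\rfloor}(tT)}T\to S(x,0)-S(x,t),\qquad S=-\frac1{4\beta}\int\big[N_0(\lambda,\tfrac\beta2)-N_0(\lambda,-\tfrac\beta2)\big]d\lambda .\tag6$$

Half-infinite domains are covered too. By the Lieb–Robinson bound [18], they can be cut at a large enough $K$ without changing the limit.

The proof is in the Supplementary Material. Its mechanism is as follows. Near an edge, a unitary auxiliary module almost splits into two blocks $A$ and $B$. Let $\Pi$ project on $A$. Then $\mathrm d(N_d-X_B)=\Pi\,\mathrm d(X_A-X_B)$ holds locally, with the same $\Pi$ in space and in time. So the two differentials are parallel, and their initial functional relation survives.

***Opposite magnetisation domains.—*** We now deduce Theorem 1. Formulae at $m=0,1$ are understood as limits.

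By Lemma 3 below, a charge density can be computed with any auxiliary state. In the state $e^{2hS^z}$ we choose the weight $e^{-2hk}$, so that the joint state commutes with $L$. The $2\times2$ blocks of $L$ have unit determinant and contribute nothing. Only $|0,\uparrow\rangle$ and $|n-1,\downarrow\rangle$ remain, and they give the densities
$$\mathcal X_d:\ \ m\coth(n_dh)\,g_d\quad(d\neq0),\qquad\qquad \mathcal N_0:\ \ m\,g_{2\varepsilon/\beta}(\lambda).\tag7$$
The first is even in $h$. The second is odd in $h$ and in $\varepsilon$.

We have $g_d(\lambda+i\beta e/2)+g_d(\lambda-i\beta e/2)=g_{d+e}+g_{d-e}$ and $n_{d\pm e}=n_d\pm n_e$. Substituting (7) shows that, for $d\ne0$, the slope of $\Phi$ within the domains is
$$1-\frac{\sinh^2(n_eh)}{\sinh^2(n_dh)}.$$
This is one minus the filling factor of [4]. It depends neither on $\lambda$ nor on the sign of $h$.

Cut the initial state at $\pm K$, and let $F_d$ be the density of $\mathcal N_d$. For $d\ne0$ we try
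$$N_d(x,t)=N_d(0,0)+xF_d+\kappa t\,\partial_\lambda F_d .$$
The increments of $X_{\pm1}$ are then proportional to $g_1(\lambda)(x-vt)$, with $v=-\kappa g_1'/g_1$. Hence (5) for $d=0$ is solved by the initial value at $x-vt$:
$$N_0(\lambda,\pm\tfrac\beta2;x,t)=N_0(\lambda,\pm\tfrac\beta2;0,0)\pm m\,g_1(\lambda)\,\Sigma(x-vt).\tag8$$
The sum of these two edge values is constant, so $X_0$ is constant.

For $d\neq0$, the slope of $\Phi$ is independent of $\lambda$, so the linear relation between densities also holds between their $\lambda$-derivatives. Thus (5) holds as long as $X_A-X_B$ stays in the range covered by the domains. If $F$ is its density, it can overshoot that range by at most $(|xF|+\kappa t|F'|-K|F|)_+$. Since $F$ has a fixed sign (Lemma 4), $|F'|^2\le2|F|\sup|F''|$. The overshoot is therefore $O(1/K)$, uniformly in $\lambda$.

By the contraction in Sec. S5, the true solution differs from our candidate by $O(1/K)$. Both have $N_0=O(Ke^{-|\lambda|})$, so the error in (6) vanishes as $K\to\infty$.

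Finally set $\varphi=2\arctan(\tan\frac\beta2\tanh\lambda)$. Then $\mathrm d\varphi=-2g_1\,\mathrm d\lambda$ and $v=\zeta_0\sin\varphi$. Inserting (8) into (6) gives (1). ∎

***The anisotropy dependence.—*** At the junction, (2) reads
$$j=m\sin\gamma\,\frac{\tan(\beta/2)}{2\beta}.$$
For $m>0$ this exceeds $\frac m4\sin\gamma$, its limit along neighbouring rationals of growing denominator. The discontinuity at every root of unity is therefore a property of the Schrödinger evolution itself. The strictly linear dependence on $m$, up to full polarisation, is also exact.

***Conclusions.—*** At every root of unity, the Euler limit of the XXZ chain from ergodic domains exists, is deterministic and solves (4)–(6). For opposite domains it reduces to free streaming. Our results concern macroscopic averages and give no rate of convergence. They do not cover irrational $\gamma/\pi$, where the modules that carry the spin become infinite-dimensional.

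# Supplementary Material

Throughout, $O(1)$ means bounded in operator norm, uniformly in the length of the interval.

## S1. Labels and auxiliary modules

**Gaps.** The vectors $(1,Q)$ and $(1,Q-P)$ are a basis of the lattice $\{(k,x):x\equiv kQ \bmod P\}$. Give each new label the sum of its parents' vectors. Every pair $a>0>b$ then carries a basis $(n_a,a),(n_b,b)$, with $n_a,n_b$ coprime and $n_ba-n_ab=P$.

A lattice point with $0<k<n_a+n_b$ has exactly one positive coefficient, so $x\ge a$ or $x\le b$. For $d=a+b$ and these $k$, the numbers $kQ \bmod P$ therefore avoid the *gap* $G_d=(b,a)$. The gap contains $0$, $d$ and all later labels. It also contains $d\pm s$ for $|s|<|e|$.

For $U_d$ we have $c_k^2=\sin(\beta kQ)\sin(\beta(kQ-d))$. So $n_d=n_a+n_b$, $n_0=P$, and the $c_k$ are real. The modules $U_s$ with $|s|<1$ also have dimension $P$ and real $c_k$.

**Modules.** Equation (3) is the standard solution [19] of the $RLL$ relation for the six-vertex matrix with weights $\sinh(u+i\gamma)$, $\sinh u$, $\sinh i\gamma$. A tensor product of modules has Lax operator $LL'$.

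Call $V(p,q)$ and $V(p',q')$ *unlinked* if neither $q-p'$ nor $q'-p$ equals $i\ell\gamma \bmod i\pi$ for any $1\le\ell<\min(n,n')$. The next lemma is standard highest-weight theory [20]. We include the proof because we work at a root of unity.

**Lemma 1.** *A product of two unlinked modules is irreducible. Two such products with the same sets $\{p,p'\}$ and $\{q,q'\}$ are isomorphic. The isomorphism fixing the top vector is unique, preserves levels, and is holomorphic in the parameters at fixed dimensions.*

*Proof.* Suppose a vector of level $\ell\ge1$ is killed by all $L^{\downarrow\uparrow}(u)$. For $k+k'=\ell-1$, its components obey
$$c_{k+1}\cosh(u-p'-ik'\gamma)\,v_{k+1,k'}+c'_{k'+1}\cosh(u-q+i(k+1)\gamma)\,v_{k,k'+1}=0 .\tag{S1}$$
If $\ell\ge\min(n,n')$, one equation has a single term, and $v=0$ follows recursively. Otherwise a nonzero solution exists exactly when $q-p'\equiv i\ell\gamma$. It is then unique and has no vanishing component.

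So in the unlinked case every nonzero submodule contains the top vector. Since $L$ is a symmetric matrix, the transposed argument shows that the top vector is cyclic. This proves irreducibility.

The two products have the same diagonal eigenvalues on their top vectors. In their direct sum, take the submodule generated by the sum of these vectors. By the $RLL$ relations it is spanned by products of $L^{\uparrow\downarrow}(u)$ acting on that sum, so its level zero is one-dimensional. By irreducibility it is the graph of an isomorphism. The intertwining equations are linear and holomorphic with a one-dimensional solution space, which gives holomorphy. ∎

**Unitarity.** Call a module *tame* if $L(u)$ is unitary for real $u$, after a level-preserving change of basis independent of $u$. For real $\lambda$, the modules $U_d(\lambda)$ and $U_s(\lambda)$ are unitary, because their $2\times2$ blocks lie in $SU(2)$ and the other two entries are phases. Define
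$$C_\varepsilon=U_d(\lambda-i\varepsilon)\otimes U_d(\lambda+i\varepsilon)\quad(d\ne0),\qquad C_\varepsilon=U_{2\varepsilon/\beta}(\lambda)\quad(d=0).$$

For $d\neq0$ and $|\varepsilon|<w_d$, the two factors are unlinked since $d\pm2\varepsilon/\beta\in G_d$. Let $\mathcal G$ be the isomorphism exchanging them. Schwarz reflection gives $L(u;z)^\dagger=L(u;\bar z)^{-1}$, hence $L_C^\dagger\mathcal GL_C=\mathcal G$. By uniqueness $\mathcal G$ is Hermitian. It is invertible and equals $1$ at $\varepsilon=0$, so it is positive. Thus $C_\varepsilon$ is tame, in a basis independent of $\lambda$.

In that basis $L_C$ is a Laurent polynomial in $e^{u-\lambda}$ of fixed degree, divided by a nonvanishing scalar. Unitarity bounds its coefficients. Hence, at $u=0$,
$$\|\partial_\lambda L_C\|\le Ce^{-|\lambda|}\quad\text{uniformly in }\varepsilon.\tag{S2}$$

The modules belonging to (5) are
$$A=U_{d+e}(\lambda)\otimes U_{d-e}(\lambda),\qquad B=U_e(\lambda-\tfrac{i\beta d}2)\otimes U_e(\lambda+\tfrac{i\beta d}2)$$
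for $d\ne0$, and $A=U_1(\lambda)$, $B=U_{-1}(\lambda)$ for $d=0$. All are tame. For $B$ with $n_e>1$, this is because $d\in G_e$ gives $\beta|d|/2<w_e$.

**Lemma 2.** *For each edge there is a sequence $\varepsilon_j$ approaching it with the following properties.*

*(a) All factors of $C_{\varepsilon_j}$, $A$ and $B$ are unlinked with one another and with themselves.*

*(b) In unitary bases, $C_{\varepsilon_j}$ converges, with its $u$-derivatives, to an orthogonal sum of $A$ and $B$, up to an overall sign of $L$ on each summand.*

*Proof.* (a) Choose $\varepsilon_j/\beta$ irrational, which settles all pairs of distinct factors involving $C$. For the other pairs, it suffices that the two differences $q-p'$ and $q'-p$, in units of $i\beta$, lie in the gap of the smaller module. There is no condition if that module has dimension one. The differences are:

| pair | differences |
|---|---|
| $U_a$ with itself | $a$ |
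| $U_{d+e}$ with $U_{d-e}$ | $d$ |
| $U_{d+e}$ with a factor of $B$ | $d+e,\ e$ |
| $U_{d-e}$ with a factor of $B$ | $d,\ 0$ |
| the two factors of $B$ | $e\pm d$ |
| $U_1$ with $U_{-1}$ | $0$ |

In each case they lie in the required gap.

(b) For $d=0$, one $c_k$ tends to zero, and the two blocks are read off from (3).

For $d\ne0$, let $\varepsilon\to\beta e/2$, and call the limiting product $E=V(p,q)\otimes V(p',q')$. Its top eigenvalues are those of $A=V(p,q')\otimes V(p',q)$. Equation (S1) has a solution at level $n_{d-e}$, which is a common eigenvector of $L^{\uparrow\uparrow}$ and $L^{\downarrow\downarrow}$. Its two extreme components give the eigenvalues, before normalisation,
$$\pm\cosh(u-p)\cosh(u-q),\qquad\pm\cosh(u-p'+i\gamma)\cosh(u-q'+i\gamma),$$
with equal signs. Up to this sign, they are the top eigenvalues of $B=V(p,p')\otimes V(q,q')$.

As in Lemma 1, top eigenvalues determine an irreducible module. So $A$ and $\pm B$ are composition factors of $E$. Their dimensions $n_d^2-n_e^2$ and $n_e^2$ are different and sum to $n_d^2$, so there are no others.

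Pass to a subsequence along which the bounded coefficients of the unitary $L_C$ converge. The limit is a unitary module. It is completely reducible, because $L^\dagger=L^{-1}$ is a polynomial in $L$. Traces of products of its entries agree with those of $E$. It therefore has the same composition factors. ∎

We also need a relaxation property. For any product of these modules, $L^{\uparrow\uparrow}$ is triangular. Its top eigenvalue has modulus one, and all its other eigenvalues have smaller modulus. Indeed, for a factor with $p=\lambda-i\phi$ and $1\le k<n$,
$$|\cosh p|^2-|\cosh(p+ik\gamma)|^2=\sin(k\gamma)\sin(k\gamma-2\phi)>0,\tag{S3}$$
because $0$ and $2\phi/\beta$ lie in its gap.

## S2. Almost additive charges

**Lemma 3.** *Let $W$ be a tame product of factors that are unlinked with one another and with themselves. Let $\partial$ differentiate a parameter of one factor, keeping its dimension fixed. Put $Y_I=-i\partial M_IM_I^{-1}$, and let $\mathcal X$ be the charge of that factor. Then*
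$$Y_I=1\otimes\mathcal X(I)+O(1),\qquad M_I^{-1}Y_IM_I=1\otimes\mathcal X(I)+O(1).$$
*Moreover $\|\mathcal X(I)\|\le C|I|$, and $\mathcal X(I\cup I')=\mathcal X(I)+\mathcal X(I')+O(1)$ for adjacent intervals.*

*Proof.* Let $W(s)$ be the deformed product. By Lemma 1 we can bring the two copies of the chosen factor together, exchange them, and move them back. This gives an isomorphism $W(s)\otimes W(0)\cong W(0)\otimes W(s)$, equal to the identity at $s=0$. Differentiating,
$$\partial M_1\,M_2-M_1\,\partial M_2=[\varrho,M_1M_2],$$
with $\varrho$ a fixed auxiliary matrix. Since $M^{\pm1}=O(1)$, it follows that $M_1^{-1}Y_1M_1=Y_2+O(1)$.

The left side acts trivially on the second copy, and $Y_2$ acts trivially on the first. Partial traces then show that both are within $O(1)$ of one operator acting only on the spins.

A holomorphic isomorphism changes $Y$ by an auxiliary conjugation and an $O(1)$ term. Moving the chosen factor to the first position therefore identifies this operator as $\mathcal X$. The remaining claims follow from $Y_{I\cup I'}=Y_I+M_IY_{I'}M_I^{-1}$, since $\mathcal X(I')$ commutes with $M_I$. ∎

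The lemma applies to $\mathcal X_d(z)$ throughout its strip, through $C_\varepsilon$. It applies to $\mathcal X^\pm$ through
$$V(p,\bar p)\otimes V(0,0)\cong V(p,0)\otimes V(0,\bar p).$$
Consequently, for every created label, $\mathcal N_d(\lambda,\varepsilon)$ is the charge of $\partial_\lambda C_\varepsilon$ up to $O(1)$. By (S2), its density is $O(e^{-|\lambda|})$ uniformly in $\varepsilon$.

Removing a few end sites changes $\mathcal X(I)$ by $O(1)$. This gives a fact that we use repeatedly:

**(C)** $Y_I$ commutes up to $O(1)$ with any bounded operator on $W$ and a bounded number of sites at the left end of $I$. The same holds for $M_I^{-1}Y_IM_I$ at the right end.

## S3. The relation at an edge

Fix an edge and $\lambda$. Let $W_j=C_{\varepsilon_j}\otimes A\otimes B$ in unitary bases, and let $W_*$ be its limit. Let $\Pi$ project on the summand $A$ of the first factor of $W_*$. Write $\partial_C,\partial_A,\partial_B$ for the $\lambda$-derivatives of the three factors, and put $\partial_X=\partial_A-\partial_B$.

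On the range of $\Pi$, shifting $\lambda$ in the first factor is isomorphic to shifting it in $A$, by Lemma 1. On the complement, it is isomorphic to shifting it in $B$. So there is a level-preserving auxiliary matrix $\Gamma$ such that the derivative
$$\partial_NL:=\partial_CL-\partial_BL-i[\Gamma,L]$$
satisfies
$$\partial_NL(u)=\Pi\,\partial_XL(u)\quad\text{on }W_*,\text{ for all }u.\tag{S4}$$
We use the same definition of $\partial_N$ on $W_j$. It is the derivative of a family of modules. The charges of $\partial_X$ and $\partial_N$ are, up to $O(1)$,
$$\mathcal X=\mathcal X_A-\mathcal X_B,\qquad\mathcal N^{(j)}=\mathcal N_d(\lambda,\varepsilon_j)-\mathcal X_B .$$
We take their Hermitian parts, which changes them by $O(1)$.

**Lemma 4.** *Reverse the signs of both $\partial_X$ and $\partial_N$ if necessary; the choice depends only on the edge. Then:*

*(a) $\mathcal X(I)\ge-o(|I|)$.*

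*(b) $-\eta_j|I|-C_j\le\mathcal N^{(j)}(I)\le\mathcal X(I)+\eta_j|I|+C_j$, with $\eta_j\to0$.*

*Proof.* We first show that (a) implies (b). Cut $I$ into blocks $I_b$ of length $r$. By (S4) and Lemma 3 on $W_*$,
$$Y^N_I=\sum_b\Pi_b\,\mathcal X(I_b)+O(|I|/r)+o_{j\to\infty}(1)\,|I| .$$
Here $\Pi_b$ is $\Pi$ conjugated by the monodromy of the preceding blocks. It is a projector commuting with $\mathcal X(I_b)$. Taking $r$ large, and then $j$ large, gives (b).

*Part (a) for $d\neq0$.* Consider the reducible product $E$ of Lemma 2, with $\lambda$ replaced by a complex $z$. It has a submodule $\mathsf S$ and a quotient $\mathsf Q$, which are $A$ and $\pm B$ in some order. Since $n_d$ and $n_e$ are coprime, $n_d$ does not divide $\dim\mathsf S$. Hence some matrix $Z$ acting on the second factor has a nonzero block $Z_0:\mathsf S\to\mathsf Q$.

We have $M_E^{-1}ZM_E=M_2^{-1}ZM_2$, and the corresponding block of this operator is
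$$F(z)=M_{\mathsf Q}(z)^{-1}Z_0M_{\mathsf S}(z).$$
For real $z$, $F=O(1)$ because $A$ and $B$ are tame. Now take $\mathrm{Im}\,z$ small and of sign opposite to $e$. The second factor of $E$ is then the second factor of a tame $C_\varepsilon$, so again $F=O(1)$. By the three-lines theorem, $\|F\|\le C$ between these two lines.

Choose $z=\lambda\pm i\alpha/|I|$ on that side, with $\alpha>0$ fixed. Expanding block by block and using Lemma 3,
$$M_{\mathsf Q}(\lambda)F(z)M_{\mathsf S}(\lambda)^{-1}=Z_0\otimes\exp\Big[-\frac\alpha{|I|}\sum_b\mathcal X(I_b)\Big]+O_\alpha\Big(\frac1r+\frac r{|I|}\Big).$$
This equation fixes the sign of $\mathcal X$. Let $\mu_r$ be the lowest eigenvalue of $\mathcal X(I_b)$. Sending $|I|\to\infty$ gives $e^{-\alpha\mu_r/r}\le C'+O_\alpha(1/r)$, with $C'$ independent of $\alpha$. Letting $r\to\infty$ and then $\alpha\to\infty$ proves (a).

*Part (a) for $d=0$.* If $P=2$, then $\mathcal X=\pm2g_1|I|$. Otherwise let $d'=\pm1$ be the last nonzero label, so that its parent is $e=-d'$. The operator $2(\mathcal X_{d'}-\mathcal X_{-d'})$ is the Poisson average over $\lambda$ of
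$$\mathcal N_{d'}(\cdot,\varepsilon_j)-\mathcal N_{-d'}(\cdot,\varepsilon_j).$$
Up to $o_{j\to\infty}(1)|I|$, this is $\pm\mathcal N^{(j)}$ for the edge of $d'$, because $\mathcal N_{-d'}$ is regular in a wider strip. Part (b) for that edge and dominated convergence give the claim. ∎

In each initial domain the densities are bounded harmonic functions. By Fatou's theorem they have edge values for almost every $\lambda$. Lemma 4 then shows that the initial curve is the graph of a function $\Phi$ with slopes in $[0,1]$.

In the all-up regions, the density of $X_A-X_B$ is $2g_a\neq0$, with $a=d-e$ for $d\neq0$ and $a=1$ for $d=0$. So $\Phi$ is defined on all of $\mathbb R$. Its slope in those regions is $1$, except at the edge $\varepsilon=-\beta/2$ of $d=0$, where it is $0$.

## S4. A conserved functional

Differentiating the $RLL$ relation gives the Sutherland equation [21]
$$[H_{12},L_1L_2]=i\kappa\,(L_1\,\partial_uL_2-\partial_uL_1\,L_2).$$
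For the module $W_j$ define
$$D_y=L_y^{-1}H_{y,y+1}L_y+i\kappa L_y^{-1}\partial_uL_y,\qquad H^{(y)}=H-H_{y,y+1}+D_y .$$
These operators are Hermitian, and the Sutherland equation gives $H^{(y)}L_{y+1}=L_{y+1}H^{(y+1)}$.

Fix $t$. Choose $R>K+ct+2$, where $c$ exceeds the Lieb–Robinson velocity and all the finite numbers $\kappa\sup|g_a'/g_a|$. Let $y_b=-\lfloor RT\rfloor+br$ run up to about $RT$. Write $M_b$ and $Y_b$ for the operators on $(y_0,y_b]$. Differentiating $H^{(y_0)}M_b=M_bH^{(y_b)}$ gives the exact identity
$$i[H^{(y_0)},Y_b]=J_b-\partial D_{y_0},\qquad J_b=M_b\,\partial D_{y_b}\,M_b^{-1}.\tag{S5}$$

**The two ends.** Put the auxiliary space in its top state and evolve with $H^{(y_0)}$ for a time $\tau\le tT$. On the top state with two up spins, $D_y$ acts as a number. So do $\partial_XD_y$ and $\partial_ND_y$. Their values $j_X$ and $j_N$ are $\kappa\partial_\lambda$ of the corresponding all-up densities. The following statements hold up to errors exponentially small in $T$.

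1. By the Lieb–Robinson bound, the spins within distance $T$ of either end remain up. By Duhamel's formula, the chain therefore evolves with $H$, and the auxiliary space stays in its top state. So $\partial D_{y_0}$ acts on the state as $j_X$ or $j_N$.

2. The same is true of $J_b$ at the right end. In applying $M_b^{-1}$, the auxiliary space passes through the last $T$ up spins. There its level can only decrease, and by (S3) it reaches the top exponentially fast.

Define the heights
$$\xi_b=\frac{Y^X_b+\tau j_X}T+\text{const},\qquad n_b=\frac{Y^N_b+\tau j_N}T+\text{const},$$
with constants matching the normalisation in the main text. By (S5) and statements 1 and 2, their values at both ends are deterministic as $T\to\infty$, and move with velocity $(j_X,j_N)$. At the right end this uses the law of large numbers at $t=0$, shown in Sec. S5. As $j\to\infty$, these two points lie on the all-up parts of the graph of $\Phi$. They stay there by the choice of $R$.

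**The functional.** Let $G(n,\xi)$ be a polynomial, with a fixed operator ordering. Let $\Delta$ denote the difference, and a bar the average, of the values at $b+1$ and $b$. Put
$$\mathcal F=\sum_b\bar G_b\,\Delta\xi_b .$$

**Lemma 5.** *For each $r$ and all sufficiently large $j$, as $T\to\infty$,*
$$\langle\mathcal F\rangle_t-\langle\mathcal F\rangle_0=j_X\int_0^t\big[G_{\rm right}-G_{\rm left}\big]dt'+O(1/r),$$
*with an error constant independent of $r$ and $j$.*

*Proof.* By (S5), $T\dot\xi_b=J^X_b-(\partial_XD_{y_0}-j_X)$, and likewise for $n_b$.

The bracket cancels in $\Delta\dot\xi_b$. Inside $\dot G_b$ we commute it to the far left using (C), where it annihilates the state. The total cost is $O_j(T^{-2})$.

In the remaining terms we sum by parts, using $\Delta(GJ)=\bar G\,\Delta J+\Delta G\,\bar J$. By (C) we may then move $J_b$, $\Delta n_b$ and $\Delta\xi_b$ to the right of the heights, and apply the ordinary chain rule. The error is $O_j(r^2T^{-3})$ per block. In expectation we obtain
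$$\dot{\mathcal F}=\frac1T\big[GJ^X\big]_{\rm left}^{\rm right}+\frac1{T^2}\sum_b\big(\partial_nG_b\,\Omega^N_b+\partial_\xi G_b\,\Omega^X_b\big)+O_j(rT^{-2}),$$
where
$$\Omega_b^N=\bar J^N_b\,\Delta Y^X_b-\Delta Y^N_b\,\bar J^X_b,\qquad\Omega^X_b=[\bar J^X_b,\Delta Y^X_b].$$

After conjugation by $M_b^{-1}$, each $\Omega_b$ is a fixed operator on $W_j$ and $r+2$ sites. It is therefore continuous as $j\to\infty$.

On $W_*$, equation (S4) gives $\Delta Y^N=\Pi\,\Delta Y^X$ and $\bar J^N=\Pi\,\bar J^X$. Hence $\Omega^N=\Pi\,\Omega^X$. The operator $\Omega^X$ is the commutator of a block charge with operators at the ends of the block. By (C), applied to the two summands of $W_*$, its norm is bounded *independently of $r$*.

So $\|\Omega_b^{N}\|,\|\Omega_b^{X}\|\le C$ for all large $j$. The heights are bounded uniformly in $j$ by (S2). There are $O(T/r)$ blocks and the time is $O(T)$, so the bulk term contributes $O(1/r)$. Statements 1 and 2 evaluate the end terms. ∎

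## S5. Proof of Theorem 2

**Existence and uniqueness.** Regard (5) as a map on bounded edge values, extended harmonically into the strips. For two inputs, let $\mu_d$ be half the supremum of their difference for $d\ne0$, and let $\mu_0$ be the supremum over both edges. For the initial labels $\mu_d=0$.

The maximum principle gives $|\delta X_d|\le\mu_d$ and $|\delta N_e|\le2\mu_e$. The slopes of $\Phi$ lie in $[0,1]$, so the change in the right side of (5) is a convex combination of $\delta X_A$ and $\delta X_B$. The outputs therefore satisfy
$$\mu_d'\le\max\Big\{\frac{\mu_{d+e}+\mu_{d-e}}2,\ \mu_e\Big\},\qquad\mu'_0\le\max\{\mu_1,\mu_{-1}\}.$$
Give the $k$-th created label the weight $1-3^{-k}$. Parents have smaller weights, and
$$1-\tfrac12\big(3^{-k-1}+3^{-k+1}\big)<1-3^{-k}.$$
The map is thus a strict contraction in the norm $\max_d\mu_d/\text{weight}_d$.

**Classical limit at a fixed time.** Take the charges and $S^z$ on $(y_0,xT]$ and divide them by $T$. Add the same constants as in Sec. S4.

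By Lemma 3, each charge is within $O(T/r+r)$ of a sum over blocks of length $r$. The commutator of two such sums is $O(rT)$. The rescaled operators and their adjoints therefore commute in norm as $T\to\infty$. Modulo sequences tending to zero in norm, they generate a commutative $C^*$-algebra.

Any ultrafilter limit of the states at time $tT$ is a probability measure on the spectrum of this algebra. We obtain random functions $N_d(\lambda,\varepsilon;x)$ and $S(x)$. They are Lipschitz in $x$, and the $N_d$ are bounded and harmonic. They satisfy (4), and the inequalities of Lemma 4 hold pointwise.

At $t=0$ these functions are deterministic. Indeed,
$$\mathcal X(I)=\frac1r\sum_{y\in I}\mathcal X\big((y,y+r]\big)+O(|I|/r+r),$$
and the mean ergodic theorem applies in each domain.

**The edge equations.** Fix $\lambda$ at which the initial edge values exist. Write $\xi(x)$ and $n^{(j)}(x)$ for the limits of the heights of Sec. S4. Comparison with a coarse partition shows that $\mathcal F$ becomes $\int G(n^{(j)},\xi)\,\mathrm d\xi$.

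Approximate $(n-\Phi(\xi))^2$ uniformly by polynomials on a compact set containing all the heights. This function vanishes on the initial curve and, as $j\to\infty$, at the two ends. Lemma 5, with $r$ arbitrarily large, gives
$$\mathbb E\int\big(n^{(j)}-\Phi(\xi)\big)^2\,\mathrm d\xi\longrightarrow0\qquad(j\to\infty).$$

Put $\delta=n^{(j)}-\Phi(\xi)$. By Lemma 4, $\xi$ is nondecreasing and
$$|\delta(x)-\delta(x')|\le|\xi(x)-\xi(x')|+2R\eta_j .$$
Also $\delta\to0$ at the left end. The integral is therefore at least $\frac13(\sup|\delta|-o(1))_+^3$, so $\sup|\delta|\to0$ in probability.

By the theorems of Fatou and Fubini, for each $x$ the random functions almost surely satisfy (5) for almost every $\lambda$. Uniqueness makes them deterministic and independent of the ultrafilter. This is mean-square convergence of the charges.

**The magnetisation.** The charge of $\partial_\varepsilon V(\lambda-i\varepsilon,\lambda+i\varepsilon)$ is, up to $O(1)$,
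$$\widetilde{\mathcal N}=-i\mathcal X^+(\lambda-i\varepsilon)+i\mathcal X^-(\lambda+i\varepsilon).$$
Holomorphy gives $\partial_\varepsilon\mathcal N_0=\partial_\lambda\widetilde{\mathcal N}$.

As $\lambda\to\pm\infty$, the Lax operator (3) tends to $e^{\mp2i\varepsilon s^z}$ times a diagonal unitary independent of $\varepsilon$, and its $\varepsilon$-derivative converges as well. In the macroscopic limit, therefore, $\widetilde N\to\mp2S$. The terms proportional to $t$ are total $\lambda$-derivatives and integrate to zero. It follows that
$$\int\big[N_0(\lambda,\varepsilon)-N_0(\lambda,-\varepsilon)\big]\,d\lambda=-8\varepsilon S .$$
Letting $\varepsilon\to\beta/2$, with domination by (S2), gives the expression for $S$ in (6).

Finally, the continuity equation gives
$$\mathcal J_y(\tau)=S^z_{(y_0,y]}(0)-S^z_{(y_0,y]}(\tau)+\mathcal J_{y_0}(\tau).$$
After division by $T$, the first two terms converge in mean square. The last is exponentially small on the state. This proves (6). ∎

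## References

[1] I. Bloch, J. Dalibard and W. Zwerger, Rev. Mod. Phys. **80**, 885 (2008).

[2] O. A. Castro-Alvaredo, B. Doyon and T. Yoshimura, Phys. Rev. X **6**, 041065 (2016).

[3] B. Bertini, M. Collura, J. De Nardis and M. Fagotti, Phys. Rev. Lett. **117**, 207201 (2016).

[4] M. Collura, A. De Luca and J. Viti, arXiv:1707.06218.

[5] M. Collura, A. De Luca, P. Calabrese and J. Dubail, arXiv:2001.04948.

[6] M. Borsi, B. Pozsgay and L. Pristyák, Phys. Rev. X **10**, 011054 (2020); B. Pozsgay, Phys. Rev. Lett. **125**, 070602 (2020).

[7] T. Prosen and E. Ilievski, Phys. Rev. Lett. **111**, 057203 (2013); T. Prosen, Nucl. Phys. B **886**, 1177 (2014).

[8] K. Takasan, arXiv:2612.51189.

[9] J.-M. Stéphan, arXiv:1707.06625.

[10] Ž. Krajnik, arXiv:2612.05902.

[11] C. Boldrighini, R. L. Dobrushin and Yu. M. Sukhov, J. Stat. Phys. **31**, 577 (1983).

[12] D. A. Croydon and M. Sasada, arXiv:2003.06526.

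[13] A. Aggarwal and M. Nicoletti, arXiv:2611.23805.

[14] E. Ilievski, M. Medenjak and T. Prosen, Phys. Rev. Lett. **115**, 120601 (2015); A. De Luca, M. Collura and J. De Nardis, arXiv:1612.07265.

[15] M. Takahashi and M. Suzuki, Prog. Theor. Phys. **48**, 2187 (1972); A. N. Kirillov and N. Yu. Reshetikhin, J. Phys. A **20**, 1565 (1987); A. Kuniba, K. Sakai and J. Suzuki, Nucl. Phys. B **525**, 597 (1998).

[16] B. Doyon, H. Spohn and T. Yoshimura, arXiv:1704.04409; F. Hübner and B. Doyon, arXiv:2411.04922.

[17] L. Tartar, in *Nonlinear Analysis and Mechanics: Heriot-Watt Symposium*, Vol. IV (Pitman, 1979).

[18] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972).

[19] L. D. Faddeev, arXiv:hep-th/9605187.

[20] V. O. Tarasov, Theor. Math. Phys. **63**, 440 (1985).

[21] B. Sutherland, J. Math. Phys. **11**, 3183 (1970).
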